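# Interior uniqueness for fully anisotropic elasticity in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the elastic Dirichlet-to-Neumann map determines a smooth density and all 21 components of a smooth stiffness tensor, with no gauge. We assume that the qP branch is separate, that the qP geometry satisfies the usual convexity conditions, and that one of the two tensors being compared avoids a fixed proper algebraic set. We also prove local boundary rigidity and global lens rigidity for such elastic Finsler metrics, and the conjecture that a generic stiffness tensor is determined by its slowness surface.

## 1. Introduction

### Setting

Let $\mathbb E$ be the 21-dimensional space of real tensors on $\mathbb R^3$ with $a_{ijkl}=a_{jikl}=a_{klij}$. Put
$$\Gamma_a(p)_{il}=a_{ijkl}p_jp_k,\qquad W_a(p,q)=q^T\Gamma_a(p)q,\qquad P_a(p,z)=\det(\Gamma_a(p)-zI).$$
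The slowness surface is $\{P_a(p,1)=0\}$. Let $\mathbb E_+$ be the set of tensors that are positive definite on symmetric matrices and for which the largest eigenvalue $\lambda_a(p)$ of $\Gamma_a(p)$ is simple for all real $p\ne0$. This is the separation condition of Ilmavirta, Kirkkopelto and Kykkänen [1]. It is open and holds for positive isotropic tensors. Being a maximum of positive definite quadratic forms, $\lambda_a$ has positive definite Hessian.

Let $M\subset\mathbb R^3$ be a compact domain with smooth connected boundary. A *medium* is a smooth pair $(c,\rho)$ on $M$ with $\rho>0$ and $a=c/\rho$ valued in $\mathbb E_+$. Its Dirichlet-to-Neumann map $\Lambda_{c,\rho}$ sends boundary displacement to boundary traction for
$$\rho\,\partial_t^2u_i=\partial_j(c_{ijkl}\partial_ku_l)\quad\text{in }(0,\infty)\times M,$$
with zero initial data.

*Rays* are the trajectories of the Hamiltonian flow $\Phi_t$ of $\lambda_{a(x)}(p)/2$ on $\{\lambda=1\}$. They are the geodesics of the qP Finsler metric $F$ dual to $\sqrt\lambda$, whose distance we call $d$. The *lens data* record the two endpoints, the tangential parts of $p$ there, and the travel time of each ray crossing $M$. Convexity always refers to rays.

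### Previous results

For isotropic media, interior uniqueness under geometric hypotheses is due to Rachele, Stefanov–Uhlmann–Vasy, Bhattacharyya and Zhai [2]; see also the recent [3]. Some parameters of transversely isotropic media can be recovered when others are known [4]. There are uniqueness theorems for piecewise analytic media with symmetry, for piecewise constant media [5], and for planar media with elliptical slowness curves [6].

For smooth fully anisotropic media, the best result I know is that of Ilmavirta, Salo, Schlüter and Windisch [7]. They determine the *boundary values* of $c$ and $\rho$ for generic pairs of media. They leave the normal derivatives open, and present their theorem as a first step toward the conjecture of generic interior uniqueness.

General Finsler metrics are not boundary rigid [8], but the counterexamples do not appear to be elastic [1]. De Hoop, Ilmavirta, Lassas and Várilly-Alvarado [9] proved that a generic planar stiffness tensor is determined by its slowness surface, and conjectured the same in dimension three.

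### New results

Section 3 defines a set $\mathcal G\subset\mathbb E_+$ by removing a proper algebraic subset of $\mathbb E$. It is open, dense and of full measure in $\mathbb E_+$, and invariant under rotations and positive scalings. Our global hypotheses are:

* **(H1)** $a(x)\in\mathcal G$ for all $x\in M$.
* **(H2)** Some $\phi\in C^\infty(M)$ satisfies $(\phi\circ\gamma)''>0$ along all rays $\gamma$ of $a$.

**Theorem 1.** Let $(c,\rho)$ and $(\tilde c,\tilde\rho)$ be media for which $\partial M$ is strictly convex. Suppose the first satisfies (H1) and (H2). If $\Lambda_{c,\rho}=\Lambda_{\tilde c,\tilde\rho}$, then $c=\tilde c$ and $\rho=\tilde\rho$ in $M$.

**Theorem 2.** Let $a,\tilde a:M\to\mathbb E_+$ be smooth, with $a(x_0)=\tilde a(x_0)\in\mathcal G$ at one point $x_0\in\partial M$.

(a) If $\partial M$ is strictly convex at $x_0$ for both, and $d=\tilde d$ for pairs of boundary points near $x_0$, then $a=\tilde a$ in a neighborhood of $x_0$ in $M$.

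(b) If $\partial M$ is strictly convex for both, $a$ satisfies (H1) and (H2), and the qP lens data agree, then $a=\tilde a$ in $M$.

**Theorem 3.** For $a$ outside a proper algebraic subset of $\mathbb E$, the polynomial $P_a$ is irreducible, and $P_{\tilde a}=P_a$ implies $\tilde a=a$.

Theorem 3 proves the conjecture of [9]. It also shows that in Theorem 2 it suffices for the qP speeds at $x_0$ to agree in an open set of directions.

Some such condition is necessary in (a). In $\{x_3\le0\}$, compare $a=e^{-x_3}a_0$ with $\tilde a=e^{-x_3}\tilde a_0$, where $\tilde a_0$ is the mirror image of $a_0$ in the boundary plane. The boundary is strictly convex for both. Reverse a path joining two boundary points and reflect its horizontal part through their midpoint. This exchanges the two lengths, so $d=\tilde d$ on the boundary.

**Scope.** We assume no symmetry, analyticity or closeness of the two media. Hypotheses (H1) and (H2) are open. They hold, for example, when $a$ is $C^1$-close to a constant in $\mathcal G$, with $\rho$ arbitrary. The genericity in (H1) is pointwise: the global theorems do not cover fields that cross the exceptional set, and I do not claim that (H1) holds on a dense set of fields.

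**Method.** One travel time per ray must determine 21 functions. The local theorems for scalar and invertible matrix weights [10] therefore do not apply, and Section 2 proves a unique continuation theorem that does. Section 3 verifies its hypothesis by showing that *every* polar curve of a generic slowness surface is irreducible. Sections 4 and 5 prove Theorems 2 and 1.

## 2. Unique continuation for a transport equation

The notation in this section is independent of the rest. Write $x=(x',x_3)$, $\omega=(\cos\theta,\sin\theta)$ and $v=(\omega,\mu)$. Near the circle $\{x=0,\mu=0\}$ in $(x,\theta,\mu)$-space, consider
$$X=X_0+B,\qquad X_0=v\cdot\partial_x,\qquad B=b\,\partial_\mu+b'\partial_\theta,$$
where $b,b'$ are smooth and real and $b>0$. For $\mathbb R^n$-valued $f(x)$, let
$$\mathcal Wf=\sum_{|\alpha|\le m}w_\alpha(x,\theta,\mu)\cdot\partial^\alpha f,\qquad w(x,\theta,\mu;\zeta)=\sum_{|\alpha|=m}w_\alpha\zeta^\alpha,$$
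with smooth real coefficients. For $\zeta\in\mathbb C^3\setminus0$, the vector field
$$J_\zeta=(\partial_\theta v\cdot\zeta)\,\partial_\mu-\zeta_3\,\partial_\theta$$
is tangent to the complex curve $\{\zeta\cdot v=0\}$ and does not vanish on it.

**Theorem 4.** Suppose that whenever $\theta$ is real, $\zeta\in\mathbb C^3\setminus0$ and $\zeta\cdot v(\theta,0)=0$, the vectors $(J_\zeta^kw)(0,\theta,0;\zeta)$, $k\ge0$, span $\mathbb C^n$. Let $u(x,\theta,\mu)$ and $f(x)$ be smooth, satisfy $Xu=\mathcal Wf$, and vanish for $x_3>-\kappa|x'|^2$, where $\kappa>0$. Then $f=0$ near $0$.

The proof uses an energy estimate of Mukhometov–Pestov type, F. John's ultrahyperbolic operator, and exponential weights as in Uhlmann–Vasy [10]. Our weight is constant along the flow.

### An energy estimate

Call $Z_1=\partial_\theta$ and $Z_2=\partial_\mu$ *vertical*. Let $\|U\|_k$ be the sum of the $L^2(dx\,d\theta\,d\mu)$ norms of the vertical derivatives of order at most $k$, with $\|\cdot\|_{-1}=0$.

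**Lemma 5.** For each $k\ge1$ there are $\delta,C>0$ such that
$$\|U\|_k+\|\nabla_xU\|_{k-1}\le C\|XU\|_k$$
for all $U\in C_c^\infty$ supported in $|\mu|<\delta$. The constants depend only on $k$, a positive lower bound for $b$, and bounds for finitely many derivatives of $b,b'$.

*Proof.* We may take $U$ real and $\delta<1$. The fields $Y_i=[Z_i,X_0]=(Z_iv)\cdot\partial_x$ commute and are skew-adjoint. For a real test function $\varphi$ supported in $|\mu|<1$, Plancherel in $x$ and integration by parts give
$$2\sum_i\langle Z_iX_0\varphi,Y_i\varphi\rangle=\int(|\xi|^2+\mu\xi_3\,\omega\cdot\xi')|\hat\varphi|^2\ge\tfrac12\|\nabla_x\varphi\|_0^2.\tag{1}$$
For $Z=Z_i$ and $Y=Y_i$ we have the pointwise identity
$$\begin{aligned}2(BZ\varphi)Y\varphi={}&B(Z\varphi\,Y\varphi)+Z(B\varphi\,Y\varphi)-Y(B\varphi\,Z\varphi)\\&+([B,Z]\varphi)Y\varphi-([B,Y]\varphi)Z\varphi-([Z,Y]\varphi)B\varphi.\end{aligned}$$
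Every product on the right has a vertical factor. Hence
$$|\langle BZ_i\varphi,Y_i\varphi\rangle|\le C\|\varphi\|_1(\|\varphi\|_1+\|\nabla_x\varphi\|_0).\tag{2}$$

For a word $I\in\{1,2\}^{k-1}$, let $Z_I$ be the corresponding derivative, and let $I\setminus r$ omit the $r$th letter. Then
$$Z_iZ_IXU=Z_iX_0Z_IU+BZ_iZ_IU+\sum_rY_{I_r}Z_iZ_{I\setminus r}U+O_{L^2}(\|U\|_k+\|\nabla_xU\|_{k-2}).$$
Pair with $Y_iZ_IU$ and sum over $i,I$. The third term contributes
$$(k-1)\sum_{|I'|=k-2}\Big\|\sum_iY_iZ_iZ_{I'}U\Big\|_0^2\ge0.$$
By (1), (2) and induction on $k$,
$$\|\nabla_xU\|_{k-1}\le C(\|XU\|_k+\|U\|_k).$$
The right side therefore also bounds $\|XZ_IU\|_0$ for $|I|\le k$. Integrating $X(\mu\varphi^2)$ gives $\|\varphi\|_0\le C\delta\|X\varphi\|_0$ for small $\delta$. Thus $\|U\|_k\le C\delta(\|XU\|_k+\|U\|_k)$, and we absorb the last term. ∎

Under the rescaling $x=(\sigma y',\sigma^2y_3)$, $\mu=\sigma\nu$, with $0<\sigma\le1$,
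$$\sigma X=\omega\cdot\partial_{y'}+\nu\partial_{y_3}+b\partial_\nu+\sigma b'\partial_\theta.\tag{3}$$
So the lemma applies uniformly to all these rescalings.

### Proof of Theorem 4

**Step 1: the weight.** By compactness there are $K$ and $c>0$ such that, for $x$ near $0$ and $e\in\mathbb C^n$,
$$\sum_{k\le K}|\zeta|^{K-k}\,|(J_\zeta^kw)(x,\theta,0;\zeta)\cdot e|\ge c|\zeta|^{K+m}|e|\quad\text{if }\zeta\cdot v(\theta,0)=0.\tag{4}$$
Put $k_*=2K(K+2)+5$. We work where $x$ is small and $|\mu|<\delta$, with $\delta$ admissible in Lemma 5 for all $k\le k_*$ and all rescalings (3).

Since $X$ is transverse to $\{\mu=0\}$, we can solve $X\psi=0$ with $\psi=x_3$ there. Taylor expansion gives
$$\psi=x_3-\mu^2\beta(x,\theta,\mu),\qquad\beta|_{\mu=0}=1/(2b).$$
Shrink the domain so that $\beta$ has a positive lower bound. Choose a smooth $\chi$ equal to $1$ on $[-\epsilon,\infty)$ and to $0$ on $(-\infty,-2\epsilon]$. For small $\epsilon$, the functions $u^\flat=\chi(\psi)u$ and $f^\flat=\chi(x_3)f$ have compact support. They satisfy
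$$Xu^\flat=\mathcal Wf^\flat+r,\qquad r=0\ \text{ where }\psi>-\epsilon.$$
For small $h>0$, set $\tau=h^{-2}$, $s=\mu/h$ and $\zeta=i\xi-\tau e_3$. Define
$$g=e^{\tau x_3}f^\flat,\qquad\|g\|_*=\big\||\zeta|^{K+m}\hat g\big\|_{L^2},\qquad N=\|g\|_*+e^{-\epsilon\tau/2}.$$
We shall prove $\|g\|_*=o(1)N$ as $h\to0$. Then $\|g\|_*\le e^{-\epsilon\tau/2}$ for small $h$, which forces $f=0$ for $x_3>-\epsilon/2$.

**Step 2: regularity at scale $h$.** Say that an $h$-dependent function $G$ belongs to $\mathcal S_k$ if
$$\|s^l\partial_\theta^i\partial_s^jG\|_{L^2(dx\,d\theta\,ds)}=O(h^{-\gamma}N)\quad\text{for all }i+j\le k,\ l\ge0,\ \gamma>0.$$

*Claim.* Let $2\le k\le k_*$, $U\in C_c^\infty$ and $XU\in\mathcal S_k$. Then $U\in h\mathcal S_{k-1}$. Moreover, $\partial_{x'}U$ and $h\partial_{x_3}U$ satisfy the $\mathcal S_{k-2}$ bounds on $|s|\le1$.

To prove this, put $\sigma=h^{1-\gamma}$. On the tail $|\mu|\ge\delta\sigma/4$, recover $U$ by integrating $XU$ along the flow in the direction of increasing $|\mu|$. There $|s|\ge\delta h^{-\gamma}/4$, so the $L^2$ norm of $U$ on the tail is $O(h^\infty)N$. Lemma 5 gives $\|U\|_k=O(h^{-k-1})N$. By interpolation, all vertical derivatives of $U$ of order at most $k-1$ are $O(h^\infty)N$ on the tail.

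Now multiply $U$ by a cutoff in $\mu/\sigma$ that equals $1$ for $|\mu|\le\delta\sigma/2$ and is supported in $|\mu|<\delta\sigma$. Its commutator with $X$ lives in the tail. Apply Lemma 5 to (3) at order $k-1$. Since $\partial_\nu=h^{-\gamma}\partial_s$, and $|s|\le h^{-\gamma}$ on the support, we get each asserted bound with a loss $h^{-C\gamma}$, where $C$ is independent of $\gamma$. As $\gamma$ is arbitrary, the claim follows.

**Step 3: commuting with John's operator.** The operator
$$J=(\partial_\theta v\cdot\partial_x)\partial_\mu-\partial_{x_3}\partial_\theta$$
commutes with $X_0$ and with $\partial_x$. Consider the monomials
$$Q=\tau^i\partial_x^\alpha J^k,\qquad i+|\alpha|+k=K,$$
and call $|\alpha|+2k$ the height of $Q$. Then
$$[X,Q]=\sum\tau^{-j}V_{j+1}Q'.\tag{5}$$
Here $0\le j\le K$, each $Q'$ is such a monomial of smaller height, and $V_{j+1}$ is a vertical operator of order at most $j+1$ with smooth $h$-independent coefficients. If $k=0$, only terms with $j\ge1$ occur.

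Indeed, expand $[X,Q]=[B,Q]$ by Leibniz' rule. The iterated commutator of $B$ with $k'$ copies of $J$ and $l$ copies of $\partial_x$ has order at most $k'+1$ and contains at most $k'$ derivatives in $x$. It is therefore a sum of terms $V_{j'+1}\partial_x^{\alpha'}$ with $|\alpha'|=k'-j'$. Restoring the total degree to $K$ produces the factor $\tau^{-j'-l}$. This proves (5).

Put $U_Q=e^{\tau\psi}Qu^\flat$ and $\widetilde V_j=e^{\tau\psi}V_je^{-\tau\psi}$. Since $\tau\psi=\tau x_3-s^2\beta$, the operator $\widetilde V_j$ maps $\mathcal S_l$ to $h^{-j}\mathcal S_{l-j}$. Let $D=\partial_x-\tau e_3$ and $w_Q=\tau^i\zeta^\alpha J_\zeta^kw$. Then
$$XU_Q=e^{-s^2\beta}w_Q(x,\theta,hs;D)\cdot g+\sum\tau^{-j}\widetilde V_{j+1}U_{Q'}\pmod{h^2\mathcal S_{k_*}}.$$
The remainder consists of $e^{\tau\psi}Qr$ and the terms with fewer derivatives on $f^\flat$. The first term on the right lies in $\mathcal S_{k_*}$.

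Apply the claim inductively in the height. There are at most $2K$ steps, each losing at most $K+2$ derivatives. We obtain $XU_Q\in\mathcal S_5$ for every $Q$, and
$$XU_Q=e^{-s^2\beta}w_Q(x,\theta,hs;D)\cdot g+\sum\widetilde V_1U_{Q'}\pmod{h\mathcal S_2}.\tag{6}$$
The sum is absent when $k=0$.

**Step 4: freezing coefficients.** Take a standard partition $\sum_j\chi_j(x)^2=1$ on balls of radius $h^{1/2}$ with centers $x_j$ and bounded overlap. Each derivative of $\chi_j$ costs $h^{-1/2}\ll\tau$, so $\sum_j\|\chi_jg\|_*^2\asymp\|g\|_*^2$. Put
$$b_j=b(x_j,\theta,0),\qquad G_{Q,j}=e^{-s^2/(2b_j)}w_Q(x_j,\theta,0;D)\cdot(\chi_jg).$$
Write $\mathcal O(t)$ for a family indexed by $j$ that satisfies the $t\mathcal S_2$ bounds after square summation in $j$. Equation (6) gives
$$X_0(\chi_jU_Q)=G_{Q,j}+\chi_jE_Q+\mathcal O(h^{1/2}),\qquad E_Q=-BU_Q+\sum\widetilde V_1U_{Q'}.\tag{7}$$
When $k=0$ it also gives
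$$(X_0+h^{-1}b_j\partial_s)(\chi_jU_Q)=G_{Q,j}+\mathcal O(h^{1/2}).\tag{8}$$
Take Fourier transforms in $x$. Set $\eta=(h\xi',h^2\xi_3)$ and $R=h^{-1/(4K+4)}$. Choose $\theta(\xi)$ measurably so that $\omega\cdot\xi'=0$.

**Step 5: frequencies $|\eta|\ge R$.** By the last part of the claim, $(h\partial_{x'},h^2\partial_{x_3})(\chi_jE_Q)=\mathcal O(1)$ on $|s|\le1$. So at these frequencies $\chi_jE_Q$ contributes $\mathcal O(R^{-1})$ on $|s|\le1$.

For each $\xi$, evaluate (7) at $s=0$, $\theta=\theta(\xi)$, using the embedding $H^2\subset L^\infty$ in $(\theta,s)$. The symbol of $X_0$ vanishes there, and so does $\zeta\cdot v$. Summing over $Q$ and using (4), we get
$$\Big(\sum_j\big\||\zeta|^{K+m}\widehat{\chi_jg}\big\|^2_{L^2(|\eta|\ge R)}\Big)^{1/2}\le C_\gamma h^{-\gamma}R^{-1}N.\tag{9}$$

**Step 6: frequencies $|\eta|\le R$.** Multiply the Fourier transform of (8) by $\exp\big(i(s\,\omega\cdot\eta'+s^2\eta_3/2)/b_j\big)$ and integrate in $s$. The left side is an exact derivative of a compactly supported function, so its integral is zero. Up to $O(h^\infty)$, the Gaussian on the right integrates to
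$$\Big(\frac{2\pi b_j}{1-i\eta_3}\Big)^{1/2}\exp\Big(-\frac{(\omega\cdot\eta')^2}{2b_j(1-i\eta_3)}\Big).$$
On the arc $|\theta-\theta(\xi)|\le1/R$, this has modulus at least $cR^{-1/2}$.

At these frequencies $|\zeta'|/|\zeta_3|\le Rh\to0$. By (4) at $\zeta=e_3$ and continuity,
$$\sum_{k\le K}|\partial_\theta^kw(x_j,\theta,0;\zeta)\cdot e|\ge c|\zeta|^m|e|.$$
By Taylor's theorem and equivalence of norms on polynomials of degree at most $K$, the $L^2$ norm of $w\cdot e$ on the arc is at least $cR^{-K-1/2}|\zeta|^m|e|$. Sum over the $Q$ with $k=0$. The expression in (9), taken over $|\eta|\le R$, is then at most
$$C_\gamma h^{-\gamma}R^{K+1}h^{1/2}N=C_\gamma h^{1/4-\gamma}N.$$
Together with (9), for small $\gamma$, this gives $\|g\|_*=o(1)N$. ∎

## 3. Polar curves of the slowness surface

In this section tensors are complex, and *generic* means in a nonempty Zariski open subset of $\mathbb E_{\mathbb C}$.

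A tensor symmetric in two indices and skew in an overlapping pair vanishes. Hence $a\mapsto W_a$ is injective. By dimension count, it identifies $\mathbb E_{\mathbb C}$ with the biquadratic forms satisfying $W(p,q)=W(q,p)$, or equivalently with the symmetric bilinear forms on $\mathrm{Sym}^2\mathbb C^3$.

Give $z$ degree two, write $\partial_\zeta=\zeta\cdot\partial_p$, and put
$$S=\{P=0\}\subset\mathbb P(1,1,1,2),\qquad C_\zeta=\{P=\partial_\zeta P=0\}.$$
On $S$, let $q$ denote an eigenvector, $\Gamma(p)q=zq$. Where the eigenvalue is simple, normalize $q(p)$ by $q^Tq=1$ and define
$$T(p;\zeta)=q^T\Gamma(\zeta)q+q^TN(\zeta,p)\,\partial_\zeta q,\qquad N(\zeta,p)_{il}=a_{ijkl}(\zeta_jp_k-p_j\zeta_k).\tag{10}$$
The matrix $N$ is skew. The function $T$ will detect the density.

**Proposition 6.** A generic tensor has the following properties.

1. $S$ is irreducible and normal. Its singularities are 16 nodes, at the points where $\Gamma-zI$ has rank one.
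2. Only scalar matrices $B$ satisfy $(Bp\cdot\partial_p-Bq\cdot\partial_q)W=0$.
3. $C_\zeta$ is reduced and irreducible for every $\zeta\in\mathbb C^3\setminus0$.
4. $W_e(p,q)$ does not vanish identically on $C_\zeta$, for any $e\in\mathbb E_{\mathbb C}\setminus0$ and $\zeta\ne0$.
5. $T(\cdot\,;\zeta)$ does not vanish identically on $C_\zeta$, for any $\zeta\ne0$.

We define $\mathcal G$ as the intersection of $\mathbb E_+$ with the largest Zariski open set on which these properties hold.

*Proof.* **Step 1: nodes.** For fixed $p\ne0$, the map $a\mapsto\Gamma_a(p)$ is onto the symmetric matrices. So for generic $a$, the map $(p,z)\mapsto\Gamma(p)-zI$ is transverse to the rank strata where $p\ne0$. Note that $S$ avoids $p=0$.

Rank zero has codimension six and does not occur. Rank-two points are smooth on $S$, and rank-one points are ordinary nodes. The Veronese surface has degree $4$ and $\mathcal O(2)^3=4$ on $\mathbb P(1,1,1,2)$, so there are 16 nodes. Thus $S$ and its affine cone are normal hypersurfaces, and (1) follows. Let $S^\circ$ be the smooth locus.

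**Step 2: four open conditions.** Property (2) and each of the following conditions are Zariski open.

* (a) $\det\Gamma(p)$ has no linear factor.
* (b) Any symmetric matrix $A(p)$ of linear forms commuting with $\Gamma(p)$ is scalar.
* (c) The polynomial $\partial_\zeta P$ is irreducible for every $\zeta\ne0$.

It suffices to give one example of each. Take $W=(p\cdot p)(q\cdot q)+(p\cdot q)^2$. Then $\det\Gamma=2(p\cdot p)^3$, giving (a). In (b), commutation gives $(A(p)-\ell(p)I)p=0$ for a linear form $\ell$. The coefficient tensor of $A-\ell I$ is then symmetric and skew in overlapping pairs, so it vanishes. In (2), taking $p\perp q$ shows that $B+B^T$ is scalar, and the remaining identity gives $B=B^T$.

For (c), take $k^3=-2$ and
$$\mathsf H(x)=\begin{pmatrix}kx_1&x_3&x_2\\x_3&kx_2&x_1\\x_2&x_1&kx_3\end{pmatrix},\qquad\det\mathsf H=-k(x_1^3+x_2^3+x_3^3).$$
Define nondegenerate quadratic forms $m_i$ by $q^T\mathsf H(x)q=\sum x_im_i(q)$. A simultaneous linear change of $p$ and $q$ lets us use $m_3$ as the Euclidean form. For $s\neq0$, take
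$$W=m_1(p)m_1(q)+s\,m_2(p)m_2(q)+m_3(p)m_3(q).$$
With $\ell_i=\partial_\zeta m_i$, the polynomial $\partial_\zeta P$ is a nonzero multiple of
$$\ell_1m_1^2+s^3\ell_2m_2^2+\ell_3(m_3-z)^2.$$
By Eisenstein's criterion for the reversed polynomial in $m_3-z$, it is irreducible unless $\ell_1m_1^2+s^3\ell_2m_2^2$ vanishes on the line $L=\{\ell_3=0\}$.

Suppose this happens. The $\ell_i$ are the entries of $2\mathsf H(\zeta)p$, and $\mathsf H(\zeta)$ has rank at least two because the Fermat cubic is smooth. So $\ell_1,\ell_2$ do not both vanish on $L$, and by the identity neither does. Their ratio on $L$ is a square of degree at most one, hence constant. Then $m_1/m_2$ is constant on $L$, so $L$ is a component of one of the three singular conics in the pencil spanned by $m_1,m_2$. Each such line determines $[\zeta]$ and then $s^3$. Thus (c) holds for all but finitely many $s$.

**Step 3: $\pi_1(S^\circ)=\mathbb Z/2$.** We use the following theorem of Fulton and Lazarsfeld [11, §9]. Let $V$ be smooth, connected and projective, let $(f_1,f_2):V\to\mathbb P^r\times\mathbb P^r$ be finite, and suppose $\dim V\ge r+2$. Then $Z=\{f_1=f_2\}$ is connected, and
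$$\pi_2(V)\xrightarrow{f_{1*}-f_{2*}}\mathbb Z\to\pi_1(Z)\to\pi_1(V)\to1$$
is exact.

Let $\mathbb P^4$ be the projective space of symmetric matrices modulo $I$. On $V=(\mathbb P^2)^3$, take
$$f_1(p,\alpha,\beta)=[\Gamma(p)],\qquad f_2(p,\alpha,\beta)=[\alpha\beta^T+\beta\alpha^T].$$
Neither map has base points, and the pair is finite. The first arrow is $(2,-1,-1)$, so $Z$ is simply connected.

Equivalently, $Z$ is the fiber product defined by $[\Gamma(p)-zI]=[\alpha\beta^T+\beta\alpha^T]$ in $\mathbb P^5$. The right side is $GL_3$-equivariant and the left side is transverse to the orbits, so $Z$ is smooth. Removing its 16 points over the nodes leaves a simply connected unramified double cover of $S^\circ$.

**Step 4: the Picard number.** On $\mathbb X=\mathbb P^2_p\times\mathbb P^2_q$, let $\mathcal E=\mathcal O(2)\boxtimes T_{\mathbb P^2}$. The sections $\Gamma_a(p)q\cdot\partial_q$ generate $\mathcal E$. So for generic $a$ the zero scheme
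$$Y=\{(p,q):\Gamma(p)q\in\mathbb Cq\}$$
is a smooth surface. It resolves $S$, with 16 exceptional lines, and $K_Y=\mathcal O(1,0)$ by adjunction. Its ideal sheaf has the Koszul resolution
$$0\to\mathcal O(-4,-3)\to\mathcal O(-2)\boxtimes\Omega^1_{\mathbb P^2}\to\mathcal I_Y\to0.$$
The Bott and Künneth formulas give three consequences.

* **(K1)** No nonzero form of bidegree $(1,2)$ vanishes on $Y$. The forms of bidegree $(2,2)$ that vanish on $Y$ are $\Omega q\cdot\partial_qW$, with $\Omega$ a constant skew matrix. This uses $H^0(\Omega^1_{\mathbb P^2}(2))=\Lambda^2\mathbb C^3$ and the vanishing of $H^1$ for line bundles on $\mathbb X$.
* **(K2)** $H^0(\mathbb X,\mathcal E(1,0))\to H^0(Y,\mathcal E(1,0))$ is onto. This uses $H^1(\operatorname{End}T_{\mathbb P^2})=0$ and $H^2(\mathcal E(-3,-3))=0$.
* **(K3)** $h^1(\Omega^1_{\mathbb X}|_Y)\le2$. This uses $H^2(\Omega^1_{\mathbb X}\otimes\mathcal E^*)=H^3(\Omega^1_{\mathbb X}(-4,-3))=0$.

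Sections of $\mathcal E(1,0)$ are matrices of cubic forms in $p$, modulo scalar matrices. The normal bundle sequence gives a map
$$\partial:H^0(\mathbb X,\mathcal E(1,0))\to H^1(T_Y\otimes K_Y)=H^1(\Omega_Y^1)^*.$$
By (K2), (K3) and Serre duality, its cokernel has dimension at most two.

The skew cubic matrices form a 30-dimensional space. The map $\partial$ kills $[A(p),\Gamma(p)]$ for $A$ symmetric and linear, because these sections come from the twisted vector fields $A(p)q\cdot\partial_q$. By (b), they form a 15-dimensional subspace. Hence the image of the *symmetric* cubic matrices has codimension at most $2+15=17$.

Next, the products $\ell(p)W_e(p,q)$, with $\ell$ linear and $e\in\mathbb E_{\mathbb C}$, span all forms of bidegree $(3,2)$. To see this, fix five linear forms. Let $[ij]$ be their product with forms $i,j$ evaluated at $q$ and the others at $p$. For disjoint pairs, $[ij]+[kl]$ is a product $\ell W_e$. Modulo the span,
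$$[12]=-[34]=[51]=-[23]=[45]=-[12],$$
so $[12]=0$, as required.

We now use Griffiths' infinitesimal Noether–Lefschetz argument [12]. Call $a$ *very general* if it avoids the countably many proper Hodge loci in this family. For such $a$, every divisor class stays of type $(1,1)$ under nearby deformations. It is therefore killed by the Kodaira–Spencer class of each $e$, and so annihilates every $\partial(\ell\Gamma_e)$. It follows that $Y$ has Picard number at most 17.

**Step 5: divisors on $S$.** Let $a$ be very general. By Step 3, $\pi_1(Y)$ is finite, so $\operatorname{Pic}Y$ is finitely generated. Its quotient by the 16 exceptional lines is $\operatorname{Cl}S=\operatorname{Pic}S^\circ$, which has rank one. Units on $S^\circ$ are constant, so Step 3 also shows that the torsion subgroup is $\mathbb Z/2$.

Let $H=\mathcal O(1,0)$ and $H'=\mathcal O(0,1)$ on $S^\circ$. We have $H^2=3$, and twice any Weil divisor is Cartier. If $D$ is numerically $rH$, then $3r$ and $6r^2$ are integers, so $r$ is an integer.

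Put $\mathcal R=\mathbb C[p,z]$ and
$$\mathcal F=\operatorname{coker}\big(\Gamma-zI:\mathcal R(-2)^3\to\mathcal R^3\big).$$
Both $\mathcal R/(P)$ and $\mathcal F$ are Cohen–Macaulay, so their sections extend across codimension two. Therefore
$$H^0(S^\circ,kH)=(\mathcal R/(P))_k,\qquad H^0(S^\circ,H'+kH)=\mathcal F_k.\tag{11}$$
On $S^\circ$, the adjugate of $\Gamma-zI$ is a nowhere vanishing multiple of $qq^T$. Thus $2H'\sim4H$, and $C_\zeta$ is the divisor of $\partial_\zeta W$. Since $\mathcal F_{-2}=0$, the class $H'-2H$ is the nonzero torsion class. Every class is therefore $kH$ or $H'+kH$.

**Step 6: proof of (3).** Suppose $C_\zeta\sim5H$ is a sum of two nonzero effective divisors. If their classes are multiples of $H$, then (11) factors $\partial_\zeta P$ modulo $P$. Since $5<\deg P$, this contradicts (c).

Otherwise their classes are $H'+kH$ and $H'+(1-k)H$, and (11) forces $k\in\{0,1\}$. Then $\partial_\zeta W=(\alpha\cdot q)(\beta(p)\cdot q)$ on $Y$, with $\alpha\ne0$ constant and $\beta$ linear. By (K1) this holds identically. But $\partial_\zeta W=2p^T\Gamma(q)\zeta$, so $\Gamma(q)\zeta=0$ whenever $\alpha\cdot q=0$. This contradicts (a).

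So (3) holds for very general $a$. Geometric integrality of fibers is a constructible condition. By Chevalley's theorem, (3) therefore holds generically.

**Step 7: proof of (4).** Suppose $W_e$ vanishes on $C_\zeta$. By (3) and (11), $W_e/\partial_\zeta W$ is a linear form $\ell\cdot p$ on $S^\circ$. By (K1),
$$W_e=\big((\ell\cdot p)\,\zeta\cdot\partial_p+\Omega q\cdot\partial_q\big)W.$$
Interchange $p,q$ and subtract. By (2), $\zeta\ell^T-\Omega$ is scalar. Its symmetric part has rank at most two, so it is zero. Hence $\ell=0$, $\Omega=0$ and $e=0$.

**Step 8: proof of (5).** Consider $\Gamma=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$, where $\lambda_i=\sum_jm_{ij}p_j^2$ and $(m_{ij})$ is a generic symmetric matrix. On the $i$th sheet $q$ is constant, so $T=\lambda_i(\zeta)$. For each $\zeta\ne0$ this is nonzero for some $i$.

The line $\partial_\zeta\lambda_i=0$ lies in none of the smooth conics $\lambda_i=\lambda_j$. It therefore contains a point where the eigenvalue is simple and $T\ne0$. Such a point persists under small changes of $(a,\zeta)$. By compactness of $\mathbb P^2_\zeta$, (5) holds on a Euclidean open set of tensors. Being constructible, it holds generically. ∎

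**Proof of Theorem 3.** Irreducibility is part (1). Suppose $P_{\tilde a}=P_a$. Then $\tilde\Gamma-zI$ also has rank two on $S^\circ$. As in Step 5, its kernel defines a nonzero two-torsion class $\tilde H'-2H$. By Step 3 there is only one such class, so (11) gives $\tilde{\mathcal F}\cong\mathcal F$.

Uniqueness of minimal resolutions gives $\tilde\Gamma-zI=G_1(\Gamma-zI)G$ with constant invertible matrices. The coefficient of $z$ shows that $G_1=G^{-1}$. Transposing, $GG^T$ commutes with all $\Gamma(p)$, so it is scalar because $P$ is irreducible. After rescaling, $G\in SO_3(\mathbb C)$ and $\tilde W(p,q)=W(p,Gq)$.

Symmetry of $\tilde W$ says that $\hat G=\mathrm{Sym}^2G$ is symmetric for the bilinear form $W$. If $G\ne I$, choose $x$ with $\hat Gx\notin\mathbb Cx$. The equations $W(\hat Gx,y)=W(x,\hat Gy)$ impose at least five independent conditions on $W$, as one sees by reducing $\hat Gx\odot y-x\odot\hat Gy$ modulo $x$. Since $\dim SO_3=3$, a generic $W$ admits only $G=I$. ∎

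We will use Proposition 6 in the following form. It holds because a germ of the irreducible curve $C_\zeta$ is Zariski dense in it.

**Corollary 7.** Let $a\in\mathcal G$, let $q(p)$ be a unit qP eigenvector, and suppose $\partial_\zeta\lambda_a(p_0)=0$, with $p_0\in\mathbb R^3\setminus0$ and $\zeta\in\mathbb C^3\setminus0$. Then neither $T(p;\zeta)$ nor any $W_e(p,q(p))$ with $e\ne0$ vanishes identically on the complex germ $\{\partial_\zeta\lambda_a=0\}$ at $p_0$.

## 4. Travel times

**Lemma 8.** Under the hypotheses of Theorem 2(a), $f=\tilde a-a$ vanishes to infinite order on $\partial M$ near $x_0$.

*Proof.* We use the sign argument familiar from Riemannian boundary determination [13]. Near $x_0$, write $\tilde F(x,v)-F(x,v)=w(x,v)\cdot f(x)$ by the fundamental theorem of calculus. For $\lambda(p)=1$ and $v=\frac12\partial_p\lambda$,
$$w(x_0,v)\cdot e=-\tfrac12W_e(p,q(p)).$$
Apply Corollary 7 with $\zeta$ the conormal. The vectors $w(x_0,v)$, $v\in T_{x_0}\partial M\setminus0$, span $\mathbb E^*$, and the same holds at nearby boundary points.

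If the lemma fails, then $f=r^kf_k$ for some minimal $k\ge0$, where $r$ is the Euclidean distance to the boundary and $f_k(y)\ne0$ at such a nearby point $y$. Choose a tangent $v$ with $w(y,v)\cdot f_k(y)\ne0$. Then $\tilde F-F$ has a strict sign at interior points near $(y,v)$.

Take a boundary point approaching $y$ from the direction $v$. The minimizers joining it to $y$, for both metrics, run through the interior with direction close to $v$. Comparing lengths gives $d\ne\tilde d$, a contradiction. ∎

**Proposition 9.** Let $a,\tilde a$ be smooth and $\mathbb E_+$-valued near $x_0$, with $a(x_0)\in\mathcal G$. Suppose they agree on $\{\phi\ge0\}$, where $\phi(x_0)=0$ and $d\phi(x_0)\ne0$. Let $\Sigma=\{\lambda_{a(x_0)}=1\}$, and let $\Sigma_0\subset\Sigma$ be the circle of covectors whose rays are tangent to $\{\phi=0\}$. Assume $(\phi\circ\gamma)''(0)>0$ for these rays, and that for all small $t_0>0$,
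$$\Phi_{2t_0}=\tilde\Phi_{2t_0}\quad\text{near }\Phi_{-t_0}(\{x_0\}\times\Sigma_0).\tag{12}$$
Then $a=\tilde a$ near $x_0$.

*Proof.* For $p\in\Sigma$, solve $\lambda_a(d_x\Theta)=1$ near $x_0$, with $\Theta=0$ on the plane $p\cdot(x-x_0)=0$ and $d_x\Theta(x_0,p)=p$. Fix a small $t_0$. For $p$ near $\Sigma_0$, solve $\lambda_{\tilde a}(d_x\tilde\Theta)=1$ by characteristics, starting with the data of $\Theta$ on the front $\Theta=-t_0$.

The Hamiltonians agree to infinite order along the tangent rays through $x_0$. So no caustic forms along these rays, and $\tilde\Theta$ is smooth near $\{x_0\}\times\Sigma_0$.

Put $u=\Theta-\tilde\Theta$. Consider a nearby point with $\phi>0$ and the characteristic of $\Theta$ through it. By convexity, this characteristic stays in $\{\phi>0\}$ either backward to $\Theta=-t_0$ or forward to $\Theta=t_0$. In both cases the corresponding characteristic of $\tilde\Theta$ reaches the point at the same time; in the second case this follows from (12). So $u=0$ for $\phi>0$.

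Subtracting the eikonal equations gives $V\cdot d_xu=w\cdot f$, where $f=\tilde a-a$ and
$$V=\int_0^1\partial_p\lambda_a(d_x\tilde\Theta+t\,d_xu)\,dt,\qquad w=\int_0^1(\partial_a\lambda)_{a+tf}(d_x\tilde\Theta)\,dt.$$
Both $u$ and $f$ vanish to infinite order at $x_0$. Thus $V$ agrees there to infinite order with the ray field $\partial_p\lambda_a(d_x\Theta)$, and $w(x_0,p)\cdot e=W_e(p,q(p))$.

Choose coordinates centered at $x_0$ with $x_3=\phi-\kappa|x'|^2$. For small $\kappa>0$, the function $x_3$ is still strictly convex along the tangent rays. The Gauss map of $\Sigma$ is a diffeomorphism, so we may replace $p$ by the variables $(\theta,\mu)$ defined by $v=V/|V'|$. After division by $|V'|$, the equation has the form in Theorem 4, with $m=0$ and $b>0$.

At $x_0$, the weight is analytic in $(\theta,\mu)$. If all $J_\zeta^kw\cdot e$ vanish at a point of $\{\zeta\cdot v=0\}$, then $W_e(p,q(p))$ vanishes on the germ $\{\partial_\zeta\lambda=0\}$. Corollary 7 gives $e=0$. So Theorem 4 applies. ∎

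**Proof of Theorem 2.** (a) By Lemma 8, $a$ and $\tilde a$ have a common smooth extension across the boundary near $x_0$. Short rays are minimizing, and the derivatives of $d$ on the boundary give their tangential covectors. A transversal unit covector is determined by its tangential part and by whether its ray enters or leaves $M$. So $d=\tilde d$ implies (12), with $\phi$ a boundary defining function that is positive outside $M$. Apply Proposition 9.

(b) By strict convexity, minimizers between boundary points are rays, so the lens data determine $d$ on the boundary. By Lemma 8 and connectedness, $f=\tilde a-a$ vanishes to infinite order on all of $\partial M$. Extend the two fields identically to a slightly larger strictly convex domain $M_1$, on which (H2) holds and in which rays leaving $M$ do not return. By (H2), no ray is trapped.

Suppose $f\not\equiv0$, and let $y$ maximize $\phi$ on $\operatorname{supp}f$. Then $d\phi(y)\ne0$. Otherwise $y$ would be a strict local minimum of $\phi$, hence an isolated point of the support.

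Each ray tangent to the level set at $y$ lies in $\{\phi>\phi(y)\}$ except at $y$, and leaves $M$ in both directions. The lens data give equality of the two flows from outside $M$ to outside $M$ near this ray. The flows also agree near its two portions away from $y$. This proves (12) at $y$. Proposition 9 gives $f=0$ near $y$, a contradiction. ∎

## 5. Proof of Theorem 1

### Step 1: boundary values

The Laplace transform of $\Lambda$ gives the Dirichlet-to-Neumann maps of $-\operatorname{div}(c\nabla)+s^2\rho$ for $s>0$. Their parameter-dependent principal symbol at a boundary point is the Dirichlet-to-Neumann map of the half-space with frozen coefficients; see de Hoop–Nakamura–Zhai [5].

Fix such a point, with inner normal $\nu$. Write $p=\xi+\sigma\nu$, with $\xi$ tangent, and $z=-s^2$. In Stroh's formulation, the half-space equation is a first-order system for displacement and traction. Its $6\times6$ matrix $\mathcal N(\xi,z)$ is polynomial in $(\xi,z)$, and $z$ occurs only as $\rho zI$ in the lower left block. Its eigenvalues are the roots $\sigma$ of $P(\xi+\sigma\nu,z)$, and the displacement part $q$ of an eigenvector satisfies $\Gamma(p)q=zq$.

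The two media have the same Cauchy data of decaying solutions. So for real $\xi$ and $z<0$, the matrices $\mathcal N$ and $\tilde{\mathcal N}$ share a three-dimensional invariant subspace.

We claim that the six roots have monodromy group $\mathfrak S_6$. The group is transitive because $P$ is irreducible. The branch locus is irreducible by Proposition 6(3), so the group is generated by the conjugates of one meridian. Take $z=1$ and a real line $\xi+\mathbb R\nu$ that is tangent to the qP sheet and avoids the nodes. The two lower eigenvalues are less than $1$ at the tangency and tend to infinity in both directions. They give four more distinct roots. So a general point of the branch locus has five distinct roots, and the meridian acts as a transposition. This proves the claim.

By analytic continuation, the span of *any* three eigenvectors of $\mathcal N$ is $\tilde{\mathcal N}$-invariant. Taking intersections, each eigenvector of $\mathcal N$ is an eigenvector of $\tilde{\mathcal N}$. Its eigenvalue $\tilde\sigma$ is a rational function on the normal cone $\{P=0\}$, integral over $\mathbb C[\xi,z]$ and homogeneous of degree one. It is therefore a linear form, $\tilde\sigma=\kappa\sigma+\ell(\xi)$. Hence
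$$\tilde{\mathcal N}=\kappa\mathcal N+\ell(\xi)I,\qquad\kappa=\tilde\rho/\rho>0.$$

Let $G(\xi+\sigma\nu)=\xi+\tilde\sigma\nu$. Comparing displacement parts gives $\tilde\Gamma(Gp)=\Gamma(p)$. By symmetry of $\tilde W$, the map $\mathrm{Sym}^2G^{-1}$ is symmetric for $W$. So is its logarithm, which is a polynomial in it. Since $G$ has the positive eigenvalues $1,1,\kappa$, this logarithm is the derivation induced by $-\log G$. Proposition 6(2) makes $G$ scalar, so $G=I$. Thus $a=\tilde a$ and $\rho=\tilde\rho$ on $\partial M$.

### Step 2: qP waves and boundary distances

Extend each medium to smooth positive coefficients on $\mathbb R^3$, constant outside a compact set. Put $A^{jk}_{il}=a_{ijkl}$ and $\vartheta=\frac12\log\rho$; subscripts on scalar functions denote derivatives. Then $\rho^{1/2}u$ solves the wave equation for
$$L=-(\partial_j+\vartheta_j)A^{jk}(\partial_k-\vartheta_k).$$
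Near a ray segment we use the standard decoupling $LQ=Q\ell$, modulo microlocally smoothing operators [14]. Here $Q$ is a column and $\ell$ a scalar pseudodifferential operator, with symbols
$$q+q_{-1}+\cdots,\qquad\lambda+\ell_1+\ell_0+\cdots,\qquad q^Tq_{-j}=0.$$
At each order one solves $(\Gamma-\lambda)q_{-j}-\ell_{2-j}q=$ known terms, which has a unique solution. If $v$ has wavefront set close to the initial covector, then $Qe^{-it\sqrt\ell}v$ solves the wave equation modulo smooth functions. Its singularities follow the rays.

For distinct $x,y\in\partial M$, we claim that $d(x,y)$ is the least $t$ for which $(t,x;0,y)$ lies in the support of the kernel of $\Lambda$. No smaller $t$ occurs, by the energy proof of finite propagation speed and the Cauchy–Schwarz inequality
$$|a(\nabla u,u_t\otimes p)|^2\le a(\nabla u,\nabla u)\,\lambda(p)|u_t|^2.$$

Conversely, take a qP wave $u_0$, of high finite regularity, that is singular exactly on a minimizing ray from $(0,y)$ to $(d,x)$. Cut it off in time just before it enters $M$. Let $u$ be the forward solution whose Dirichlet data are those of $u_0$, cut off to a small neighborhood of $(0,y)$. For $t<d$, the difference $u-u_0$ has smooth source and boundary data, and is therefore smooth.

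If the traction of $u$ vanished near $(d,x)$, its extension by zero would solve the equation there. Its singularity would then propagate across the boundary into the region where it is zero, which is impossible. This proves the claim.

So $d=\tilde d$ on the boundary. By Step 1 and Theorem 2(a), $a=\tilde a$ near $\partial M$.

### Step 3: the boundary jet of the density

We follow the idea of Kohn and Vogelius [15]. Suppose $\tilde\rho-\rho$ does not vanish to infinite order on $\partial M$. After possibly interchanging the media, $\tilde\rho-\rho\ge Cr^k$ with $C>0$ in a neighborhood $O$ of some boundary point, and $a=\tilde a$ in $O$.

Let $u_n$ solve $-\operatorname{div}(\tilde c\nabla u_n)+\tilde\rho u_n=0$ with boundary value $\chi e^{iny_1}$. Here $y_1$ is a boundary coordinate and $\chi\ne0$ is a vector-valued cutoff supported in $O$. Equality of the boundary maps and the Dirichlet principle give
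$$\int_M(\tilde c-c)(\nabla u_n,\nabla\bar u_n)+(\tilde\rho-\rho)|u_n|^2\le0.$$
The contribution from outside $O$ is $O(n^{-\infty})$, by pseudolocality of the Poisson operator. The contribution from $O$ is at least $C\int_Or^k|u_n|^2$. This is bounded below by a fixed negative power of $n$, because $|u_n|=|\chi|$ on the boundary and $\|u_n\|_{C^1}$ grows at most polynomially. We have a contradiction.

### Step 4: recovery of $a$

We may now choose the two extensions to agree outside $M$. Waves with the same Cauchy data supported outside $M$ then agree outside $M$ for $t\geq0$. Indeed, replace the first wave inside $M$ by the solution for the second medium with the same Dirichlet data. The tractions match, so the result is the second wave.

Apply this to qP waves singular on a single incoming ray. Their singularities must leave $M$ at the same time and with the same covector. So the lens data agree, and Theorem 2(b) gives $a=\tilde a$ in $M$.

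### Step 5: recovery of $\rho$

As in Rachele's isotropic work [2], the density is found in a lower-order amplitude. Put $\beta=\frac12\log(\tilde\rho/\rho)$, which is smooth and supported in $M$. Write $O(\nabla\beta)$ for a linear combination of the $\beta_j$ with smooth coefficients, homogeneous of degree zero in $p$. The symbol of $\tilde L-L$ is
$$-iN(\nabla\beta,p)+A^{jk}\beta_{jk}+O(\nabla\beta).$$
Let $\mathsf R$ be the inverse of $\Gamma-\lambda$ on $q^\perp$, extended by zero on $q$. Then $\partial_{p_k}q=-\mathsf R(\partial_{p_k}\Gamma)q$. Since $N$ is skew, the order-one terms of the two decoupling equations give
$$\tilde\ell_1=\ell_1,\qquad\tilde q_{-1}-q_{-1}=i\mathsf RN(\nabla\beta,p)q.$$
Subtract the order-zero equations and multiply by $q^T$. For $\Psi=\tilde\ell_0-\ell_0$, this gives
$$\begin{aligned}\Psi&=q^TA^{jk}q\,\beta_{jk}-iq^T(\partial_{p_k}\Gamma)\,\partial_{x_k}(\tilde q_{-1}-q_{-1})+O(\nabla\beta)\\&=\big(q^TA^{jk}q+q^TN(e_j,p)\,\partial_{p_k}q\big)\beta_{jk}+O(\nabla\beta).\end{aligned}$$
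So $\operatorname{Re}\Psi=\mathcal W\beta$, where $\mathcal W$ is a second-order operator whose principal symbol is the function $T(p;\zeta)$ in (10).

Take a ray segment of length $t$ that starts and ends just outside $M$. There $Q=\tilde Q$, and $Q$ has injective principal symbol. By Step 4, $e^{it\sqrt\ell}e^{-it\sqrt{\tilde\ell}}-I$ is microlocally smoothing at the initial covector. By Duhamel's formula and Egorov's theorem, its symbol of order $-1$ on $\{\lambda=1\}$ is
$$-\frac i2\int_0^t\Psi\circ\Phi_s\,ds.$$
So $\mathcal W\beta$ integrates to zero along every ray.

Work in the domain $M_1$ of Section 4. Let $u(x,p)$ be the integral of $\mathcal W\beta$ along the backward ray from $(x,p)$. It is smooth over the interior of $M_1$ and satisfies $Xu=\mathcal W\beta$, where $X$ generates $\Phi_t$.

Suppose $\beta\not\equiv0$, and let $y$ maximize $\phi$ on its support. As before, $d\phi(y)\ne0$. From any point with $\phi>\phi(y)$, one half of each ray misses the support. Since the full integrals vanish, $u=0$ at such points.

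Make the change of variables used in Proposition 9, with $\phi-\phi(y)$ in place of $\phi$. By the statement about $T$ in Corollary 7, Theorem 4 applies with $m=2$ and $n=1$. It gives $\beta=0$ near $y$, a contradiction. Hence $\rho=\tilde\rho$, and $c=\rho a=\tilde c$. ∎

## References

1. J. Ilmavirta, P. Kirkkopelto, A. Kykkänen, *Horizontal and vertical regularity of elastic wave geometry*, arXiv preprint, November 2025.
2. L. Rachele, *An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior*, J. Differential Equations (2000), and *Uniqueness of the density in an inverse problem for isotropic elastodynamics*, Trans. AMS (2003). P. Stefanov, G. Uhlmann, A. Vasy, *Local recovery of the compressional and shear speeds from the hyperbolic DN map*, Inverse Problems (2018). S. Bhattacharyya, *Local uniqueness of the density from partial boundary data for isotropic elastodynamics*, Inverse Problems (2018). J. Zhai, *Determination of the density in the linear elastic wave equation* (2025).
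3. *Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity*, arXiv:2611.07642.
4. M. de Hoop, G. Uhlmann, A. Vasy, *Recovery of material parameters in transversely isotropic media*, arXiv:1902.09394. Y. Zou, arXiv:1910.01052 and arXiv:2112.14455.
5. M. de Hoop, G. Nakamura, J. Zhai, *Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map*, arXiv:1803.01091. C. Cârstea, G. Nakamura, L. Oksanen, arXiv:1903.01178.
6. J. Ilmavirta, T. Saksala, H. Schlüter, *Travel time tomography for elliptically anisotropic elastic planar media*, arXiv:2610.13747.
7. J. Ilmavirta, M. Salo, H. Schlüter, D. Windisch, *Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map*, arXiv:2611.04856.
8. S. Ivanov, *Local monotonicity of Riemannian and Finsler volume with respect to boundary distances*, Geom. Dedicata (2013).
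9. M. de Hoop, J. Ilmavirta, M. Lassas, A. Várilly-Alvarado, *Reconstruction of anisotropic stiffness tensors from partial data around one polarization*, arXiv:2307.03312.
10. G. Uhlmann, A. Vasy, *The inverse problem for the local geodesic ray transform*, Invent. Math. (2016). G. Paternain, M. Salo, G. Uhlmann, H. Zhou, *The geodesic X-ray transform with matrix weights*, Amer. J. Math. (2019).
11. W. Fulton, R. Lazarsfeld, *Connectivity and its applications in algebraic geometry*, Lecture Notes in Math. 862 (1981).
12. C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press (2003), §5.3.
13. M. Lassas, V. Sharafutdinov, G. Uhlmann, *Semiglobal boundary rigidity for Riemannian metrics*, Math. Ann. (2003).
14. M. Taylor, *Pseudodifferential Operators*, Princeton University Press (1981), Chapters VIII–IX. N. Dencker, *On the propagation of polarization sets for systems of real principal type*, J. Funct. Anal. (1982).
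15. R. Kohn, M. Vogelius, *Determining conductivity by boundary measurements*, Comm. Pure Appl. Math. (1984).
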